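\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\tX}{\tilde{X}}
\newcommand{\Db}{\mathbf{D}^{\mathrm{b}}}
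\newcommand{\Dp}{\mathbf{D}^{\mathrm{perf}}}
\newcommand{\Dqc}{\mathbf{D}_{\mathrm{qc}}}
\newcommand{\cRHom}{\mathrm{R}\mathcal{H}\mathit{om}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\depth}{depth}

\title[Equidimensional categorical resolutions]
{Rational singularities and equidimensional categorical resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F08, 14B05, 14E15}
\keywords{Categorical resolution of singularities, rational singularity,
dualizing sheaf, exceptional object, Fourier--Mukai partner}

\begin{document}

\begin{abstract}
We prove that a complex projective Cohen--Macaulay variety has rational
singularities if and only if its category of perfect complexes embeds, by an
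arbitrary exact functor, into the derived category of a smooth projective
variety of the same dimension. We deduce that having rational singularities is
a derived invariant of projective varieties. We also show that the
Cohen--Macaulay assumption cannot be dropped: in each dimension $n \ge 5$ we
construct a normal variety with an irrational singular point whose perfect
complexes embed into the derived category of one of its resolutions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A singularity is rational when resolving it does not change the cohomology of
vector bundles. In categorical terms, a variety~$X$ with a
resolution~$\pi \colon \tX \to X$ has rational singularities exactly when the
pullback functor
\begin{equation*}
\pi^* \colon \Dp(X) \longrightarrow \Db(\tX)
\end{equation*}
from perfect complexes on~$X$ to the bounded derived category of~$\tX$ is fully
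faithful. This is the model for the notion of a categorical resolution of
singularities~\cite{K08,Lu10}, whose main ingredient is a full embedding
of~$\Dp(X)$ into a smooth category.

For irrational singularities the pullback functor does not work, and the known
constructions enlarge~$\Db(\tX)$ by gluing further categories to it. Lunts did
this for Du Bois singularities~\cite{Lu12}, and Kuznetsov and Lunts did it in
general~\cite{KL}. However, nothing in the definition of a categorical
resolution requires the embedding to be a pullback. So the following question,
which arises from the discussion in~\cite{Lu10,Lu12}, remains.

\begin{question}
\label{question}
Assume that~$\Dp(X)$ admits a full embedding into~$\Db(\tX)$ for some
resolution~$\tX$ of~$X$. Does~$X$ have rational singularities?
\end{question}

In this paper we show that the answer is positive for Cohen--Macaulay varieties
and negative in general. For the positive part the smooth variety does not have
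to be related to~$X$ in any way except by its dimension.

\begin{definition}
\label{def:resolution}
A \emph{geometric categorical resolution} of a projective variety~$X$ is a
smooth projective variety~$Y$ with a fully faithful exact
functor~$\Phi \colon \Dp(X) \to \Db(Y)$. We call it \emph{equidimensional}
if~$\dim(Y) = \dim(X)$.
\end{definition}

Some restriction on the dimension is necessary: a nodal plane cubic already has
a geometric categorical resolution; see Example~\ref{ex:cubic}.

Let~$n = \dim(X)$, let~$\omega_X^\bullet$ be the dualizing complex of~$X$, and
let~$\omega_X = \cH^{-n}(\omega_X^\bullet)$ be the dualizing sheaf. The trace
map of a resolution identifies~$\rR^0\pi_*\omega_{\tX}$ with a subsheaf
of~$\omega_X$, the Grauert--Riemenschneider sheaf. Our main result is the
following.

\begin{theorem}
\label{thm:main}
Let~$X$ be a projective variety that has an equidimensional geometric
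categorical resolution. Then for any resolution~$\pi \colon \tX \to X$ we have
\begin{equation*}
\rR^0\pi_*\omega_{\tX} = \omega_X.
\end{equation*}
In particular, $X$ has rational singularities at all of its Cohen--Macaulay
points.
\end{theorem}

Rational singularities are Cohen--Macaulay, so we obtain a characterization.

\begin{corollary}
\label{cor:cm}
A projective variety has rational singularities if and only if it is
Cohen--Macaulay and has an equidimensional geometric categorical resolution.
\end{corollary}

Thus, Question~\ref{question} has a positive answer for curves, for normal
surfaces, and for local complete intersections of any dimension. When the
embedding comes from an equivalence, both the Cohen--Macaulay property and the
equality of dimensions are automatic. This gives our second result.

\begin{theorem}
\label{thm:invariance}
Let~$X$ and~$X'$ be projective varieties such that~$\Dp(X) \simeq \Dp(X')$
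or~$\Db(X) \simeq \Db(X')$. Then~$X$ has rational singularities if and only
if\,~$X'$ has rational singularities.
\end{theorem}

At points that are not Cohen--Macaulay the conclusion of Theorem~\ref{thm:main}
is weaker than rationality; for instance, it holds whenever~$X$ has a small
resolution. Irrational singularities of this kind do occur.

\begin{theorem}
\label{thm:counterexample}
For each~$n \ge 5$ there is a normal projective variety~$X$ of dimension~$n$
with a resolution~$g \colon Y \to X$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item
$X$ has a single singular point, and this singularity is not rational;
\item
there is a fully faithful Fourier--Mukai functor~$\Dp(X) \to \Db(Y)$ that agrees
with~$g^*$ on a dense open subset of\,~$Y$.
\end{enumerate}
\end{theorem}

There are also nonnormal examples in each dimension~$n \ge 4$; see
Example~\ref{ex:pinched}. We do not know the answer to Question~\ref{question}
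for normal varieties of dimension~$3$ or~$4$ that are not Cohen--Macaulay.

\begin{remark}
Let us compare these statements with earlier ones. Kov\'acs~\cite{Ko} proved
that~$X$ has rational singularities if~$\cO_X \to f_*\cO_Y$ splits for a
morphism~$f \colon Y \to X$ from a variety with rational singularities. This
covers the case~$\Phi = f^*$, with no assumption on depth or dimension; our
examples show that both assumptions are needed for general functors. Stafford
and Van den Bergh~\cite{SVdB} proved that noncommutative crepant resolutions
force rational singularities; there the resolution is given by an algebra
over~$\cO_X$, whereas we assume no linearity over~$X$. Finally, the
Cohen--Macaulay and Gorenstein properties were shown to be derived invariants
in~\cite{HLS}. To our knowledge, the invariance of rational singularities has
not been established before.
\end{remark}

The proof of Theorem~\ref{thm:main} has two steps. Let~$P$ be the kernel
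of~$\Phi$, viewed as a family of objects on~$Y$ parameterized by~$X$. In
Section~\ref{sec:kernels} we identify the local sections of~$\omega_X$ with
morphisms~$P \to P \otimes \omega_Y$. These morphisms have degree zero because
the dimensions of~$X$ and~$Y$ agree. In Section~\ref{sec:trace} we associate a
differential form of top degree with any such morphism of a bounded family over
a smooth base. The pullback of~$P$ to~$\tX$ need not be bounded, but a morphism
of degree zero descends to its truncations. Therefore, the form obtained from a
section of~$\omega_X$ is regular on~$\tX$.

Theorem~\ref{thm:counterexample} is proved in Section~\ref{sec:examples}, which
is independent of the other sections. There we correct the pullback functor by
one exceptional object, and we produce this object by blowing up a given
resolution three more times.

\subsubsection*{Notation}
We work over~$\CC$, varieties are integral, resolutions are projective, and
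functors are $\CC$-linear. We write~$\Dqc(X)$ for the unbounded derived category
of quasicoherent sheaves, $\cH^i$ for cohomology sheaves, $\tau^{\ge i}$
and~$\tau^{\le i}$ for the canonical truncations, and~$\Delta$ for diagonal
embeddings. Pullbacks, pushforwards, and tensor products are understood in the
derived sense. The projections of a product of two varieties are denoted by~$p$
and~$q$, those of a triple product by~$p_{ij}$, and we set
\begin{equation*}
\Phi_P(G) = q_*(p^*G \otimes P).
\end{equation*}

\section{Kernels and dualizing sheaves}
\label{sec:kernels}

In this section we recover the dualizing sheaf of~$X$ from the kernel of an
equidimensional geometric categorical resolution. We assume that~$\dim(X) > 0$,
since otherwise our results are trivial.

\subsection{Cohomology of kernels}

We rely on the following theorem of Lunts and Orlov.

\begin{theorem}[{\cite[Corollary~9.13]{LO}}]
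\label{thm:lo}
Let~$X$ and\,~$Y$ be projective varieties with~$\dim(X) > 0$. Any fully faithful
exact functor~$\Dp(X) \to \Dp(Y)$ is isomorphic to the restriction of\,~$\Phi_P$
for some~$P \in \Db(X \times Y)$, and the
functor~$\Phi_P \colon \Dqc(X) \to \Dqc(Y)$ is fully faithful.
\end{theorem}

A functor does not determine its kernel, but it does determine the cohomology
sheaves of the kernel; this was observed by Canonaco and Stellari~\cite{CS}. We
use their observation in the following form.

\begin{lemma}
\label{lem:cohomology}
Let~$X_1$ and~$X_2$ be projective varieties, and
let~$F,F' \in \Dqc(X_1 \times X_2)$ have coherent cohomology sheaves. Assume
that for some~$i$ there are isomorphisms
\begin{equation*}
\rH^i(X_1 \times X_2, F \otimes (L_1 \boxtimes L_2)) \cong
\rH^i(X_1 \times X_2, F' \otimes (L_1 \boxtimes L_2)),
\end{equation*}
functorial in the line bundles~$L_1$ and~$L_2$. Then~$\cH^i(F) \cong \cH^i(F')$.
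\end{lemma}

\begin{proof}
Let~$d = \dim(X_1 \times X_2)$. The left side does not change if we replace~$F$
by the bounded complex~$\tau^{\ge i-d}\tau^{\le i}F$. Choose very ample line
bundles~$\cO(1)$ on both factors. By Serre vanishing, for~$L_1 = \cO(a)$,
$L_2 = \cO(a)$, and~$a \gg 0$ the left side is the space of global sections
of~$\cH^i(F)(a,a)$. The same applies to~$F'$. By functoriality, the graded
modules associated with~$\cH^i(F)$ and~$\cH^i(F')$ over the coordinate ring of
the Segre embedding are isomorphic in large degrees. Hence the sheaves are
isomorphic.
\end{proof}

\subsection{Twisted endomorphisms of a kernel}

If~$Y$ is a smooth projective variety, $T$ is any variety,
and~$Q \in \Db(T \times Y)$, we set
\begin{equation}
\label{eq:def-r}
\cR_Q = p_*\cRHom(Q, Q \otimes q^*\omega_Y).
\end{equation}
This is a bounded below complex on~$T$ with coherent cohomology. For an affine
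open subset~$U \subset T$ we have
\begin{equation}
\label{eq:sections-r}
\Gamma(U, \cH^0(\cR_Q)) =
\Hom(Q\vert_{U \times Y},\, Q\vert_{U \times Y} \otimes q^*\omega_Y).
\end{equation}

\begin{proposition}
\label{prop:omega}
Let~$(Y,\Phi_P)$ with~$P \in \Db(X \times Y)$ be an equidimensional geometric
categorical resolution of\,~$X$. Then~$\cH^0(\cR_P) \cong \omega_X$.
\end{proposition}

\begin{proof}
Let~$n = \dim(X) = \dim(Y)$ and~$\Phi = \Phi_P$. Consider the functor that
applies~$\Phi$ to the second factor,
\begin{equation*}
\Phi' \colon \Dqc(X \times X) \longrightarrow \Dqc(X \times Y),
\qquad
F \longmapsto p_{13*}(p_{12}^*F \otimes p_{23}^*P).
\end{equation*}
Base change and the projection formula give
\begin{equation}
\label{eq:phi-prime}
\Phi'(G_1 \boxtimes G_2) \cong G_1 \boxtimes \Phi(G_2)
\qquad\text{and}\qquad
\Phi'(\Delta_*A) \cong p^*A \otimes P.
\end{equation}
The right adjoint of~$\Phi'$ takes~$P \otimes q^*\omega_Y$ to the object
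\begin{equation*}
K = p_{12*}\cRHom\bigl(p_{23}^*P,\, p_{13}^!(P \otimes q^*\omega_Y)\bigr),
\end{equation*}
which is bounded below and has coherent cohomology. For line bundles~$L_1$
and~$L_2$ on~$X$ we have functorial isomorphisms
\begin{align*}
\rH^i(X \times X, K \otimes (L_1 \boxtimes L_2))
&\cong \Ext^i(L_1^\vee \boxtimes \Phi(L_2^\vee),\, P \otimes q^*\omega_Y)\\
&\cong \Ext^i(\Phi(L_2^\vee),\, \Phi(L_1) \otimes \omega_Y)\\
&\cong \Ext^{n-i}(\Phi(L_1), \Phi(L_2^\vee))^\vee\\
&\cong \Ext^{n-i}(L_1, L_2^\vee)^\vee\\
&\cong \rH^{i-n}(X, L_1 \otimes L_2 \otimes \omega_X^\bullet).
\end{align*}
The first two come from adjunction and~\eqref{eq:phi-prime}, the third is Serre
duality on~$Y$, the fourth is the full faithfulness of~$\Phi$, and the last is
Grothendieck duality on~$X$. Applying Lemma~\ref{lem:cohomology} to~$K$
and~$\Delta_*\omega_X^\bullet[-n]$, we find that
\begin{equation}
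\label{eq:cohomology-k}
\cH^i(K) = 0 \quad\text{for~$i < 0$}
\qquad\text{and}\qquad
\cH^0(K) \cong \Delta_*\omega_X.
\end{equation}

Now let~$A$ be a coherent sheaf on~$X$. The second isomorphism
in~\eqref{eq:phi-prime} gives
\begin{equation*}
\Ext^i(A, \cR_P) \cong
\Ext^i(p^*A \otimes P,\, P \otimes q^*\omega_Y) \cong
\Ext^i(\Delta_*A, K).
\end{equation*}
By~\eqref{eq:cohomology-k} this space is zero for~$i < 0$ and
equals~$\Hom(A,\omega_X)$ for~$i = 0$. Taking for~$A$ the lowest cohomology
sheaf of~$\cR_P$, we see that~$\cR_P$ has no cohomology in negative degrees.
Therefore, $\Hom(A,\cH^0(\cR_P)) \cong \Hom(A,\omega_X)$ functorially in~$A$,
and the Yoneda lemma completes the proof.
\end{proof}

\section{Trace forms and rational singularities}
\label{sec:trace}

In this section we turn twisted endomorphisms of a family into differential
forms on its base. We then use these forms to prove Theorems~\ref{thm:main}
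and~\ref{thm:invariance}.

\subsection{The trace form}

Let~$T$ be a smooth variety, let~$Y$ be a smooth projective variety, both of
dimension~$n$, and let~$Q \in \Db(T \times Y)$. Since~$T \times Y$ is smooth,
$Q$ is perfect. We define
\begin{equation*}
N_Q = p_{12*}\bigl(p_{13}^*(Q \otimes q^*\omega_Y) \otimes p_{23}^*Q^\vee\bigr)[n]
\in \Db(T \times T).
\end{equation*}
By base change, $\Delta^*N_Q \cong \cR_Q[n]$. The
evaluation~$Q \otimes Q^\vee \to \cO$ and the trace
map~$p_*q^*\omega_Y[n] \to \cO_T$ give a morphism~$\Delta^*N_Q \to \cO_T$. Let
\begin{equation*}
\varepsilon_Q \colon N_Q \longrightarrow \Delta_*\cO_T
\end{equation*}
be its adjoint. The sheaf~$\cH^{-n}(\Delta^*\Delta_*\cO_T)$ is canonically the
top exterior power of the conormal bundle of the diagonal, that is,~$\omega_T$.

\begin{definition}
The \emph{trace form map} of~$Q$ is the morphism of $\cO_T$-modules
\begin{equation*}
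t_Q = \cH^{-n}(\Delta^*\varepsilon_Q) \colon
\cH^0(\cR_Q) \longrightarrow \omega_T.
\end{equation*}
\end{definition}

By construction, $t_Q$ is compatible with isomorphisms of the object~$Q$ and
with restriction to open subsets of~$T$.

\begin{remark}
This is a variant of the construction of differential forms on the base of a
family by traces of powers of the Atiyah class; see~\cite{BF,KMa}. We will not
need to compare the two.
\end{remark}

\begin{lemma}
\label{lem:trace-iso}
Let~$(Y,\Phi_P)$ with~$P \in \Db(X \times Y)$ be an equidimensional geometric
categorical resolution of\,~$X$. Let~$T \subset X$ be a smooth dense open subset,
and let~$Q = P\vert_{T \times Y}$. Then~$t_Q$ is an isomorphism.
\end{lemma}

\begin{proof}
We show that~$\varepsilon_Q$ is an isomorphism. By the Nakayama lemma it is
enough to check this after restriction to~$T \times \{x\}$ for each closed
point~$x \in T$.

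The sheaf~$\cO_x$ is perfect on~$X$, so~$P_x = \Phi_P(\cO_x)$ is a nonzero
object of~$\Db(Y)$. The restriction of~$\Delta_*\cO_T$ to~$T \times \{x\}$
is~$\cO_x$. The restriction of~$N_Q$ is~$B\vert_T$, where
\begin{equation*}
B = p_*\bigl(P \otimes q^*(P_x^\vee \otimes \omega_Y)\bigr)[n] \in \Db(X).
\end{equation*}
For any line bundle~$L$ on~$X$, Serre duality and full faithfulness give
\begin{equation*}
\rH^i(X, B \otimes L) \cong
\Ext^{n+i}(P_x, \Phi_P(L) \otimes \omega_Y) \cong
\Ext^{-i}(\Phi_P(L), P_x)^\vee \cong
\Ext^{-i}(L,\cO_x)^\vee.
\end{equation*}
This is~$\CC$ for~$i = 0$ and zero otherwise. Taking for~$L$ high powers of an
ample line bundle, we see that~$B$ is a sheaf with Hilbert polynomial~$1$. In
other words, $B \cong \cO_{x'}$ for a closed point~$x' \in X$.

On the other hand, the fiber of~$\varepsilon_Q$ at~$(x,x)$ induces in degree
zero the trace
\begin{equation*}
\Ext^n(P_x, P_x \otimes \omega_Y) \longrightarrow \CC.
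\end{equation*}
Under Serre duality this functional corresponds to the identity of~$P_x$, so it
is nonzero. Hence the restriction~$\cO_{x'}\vert_T \to \cO_x$
of~$\varepsilon_Q$ is nonzero. It follows that~$x' = x$ and that this
restriction is an isomorphism.
\end{proof}

\subsection{Extension of forms to a resolution}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
By Theorem~\ref{thm:lo} we may assume that the categorical resolution
is~$(Y,\Phi_P)$ with~$P \in \Db(X \times Y)$. Let~$T \subset X$ be a dense open
subset over which~$\pi$ is an isomorphism; we also regard~$T$ as an open subset
of~$\tX$. Choose~$m$ such that~$\cH^i(P) = 0$ for~$i < m$, and set
\begin{equation*}
Q = \tau^{\ge m}\bigl((\pi \times \mathrm{id}_Y)^*P\bigr) \in \Db(\tX \times Y).
\end{equation*}
The natural morphism~$(\pi \times \mathrm{id}_Y)^*P \to Q$ is an isomorphism
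over~$T \times Y$.

Let~$U \subset X$ be an affine open subset, and
let~$\theta \in \Gamma(U,\cH^0(\cR_P))$. By~\eqref{eq:sections-r} this section
is a morphism~$P \to P \otimes q^*\omega_Y$ over~$U \times Y$. Truncation is a
functor, and it commutes with restriction to open subsets and with twists by
line bundles. So, pulling back~$\theta$ and applying~$\tau^{\ge m}$, we obtain a
morphism
\begin{equation*}
\tilde\theta \colon Q \longrightarrow Q \otimes q^*\omega_Y
\qquad\text{over~$\pi^{-1}(U) \times Y$},
\end{equation*}
which agrees with~$\theta$ over~$(U \cap T) \times Y$. It determines a section
of~$\cH^0(\cR_Q)$ over~$\pi^{-1}(U)$, and hence a regular form
\begin{equation*}
t_Q(\tilde\theta) \in \Gamma(\pi^{-1}(U), \omega_{\tX}).
\end{equation*}
On~$U \cap T$ this form equals~$t_{P\vert_{T \times Y}}(\theta)$. A regular form
is determined by its restriction to a dense open subset, so the
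assignment~$\theta \mapsto t_Q(\tilde\theta)$ is $\cO_X$-linear and compatible
with shrinking~$U$. Thus, it defines a morphism of
sheaves~$\cH^0(\cR_P) \to \rR^0\pi_*\omega_{\tX}$. By Lemma~\ref{lem:trace-iso}
this morphism is an isomorphism over~$T$.

Using Proposition~\ref{prop:omega}, we obtain a nonzero composition
\begin{equation}
\label{eq:composition}
\omega_X \cong \cH^0(\cR_P) \longrightarrow
\rR^0\pi_*\omega_{\tX} \hookrightarrow \omega_X.
\end{equation}
The sheaf~$\omega_X$ is torsion-free of rank one and~$X$ is projective,
so~$\End(\omega_X)$ is a finite-dimensional subalgebra of the field~$\CC(X)$.
Therefore, $\End(\omega_X) = \CC$, and~\eqref{eq:composition} is an isomorphism.
In particular, its last arrow is surjective. This proves the first statement.

For the second statement we use Kempf's argument; see~\cite[Theorem~5.10]{KM}.
Over the Cohen--Macaulay locus of~$X$ we
have~$\omega_X^\bullet \cong \omega_X[n]$, and~$\rR^i\pi_*\omega_{\tX} = 0$
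for~$i > 0$ by Grauert--Riemenschneider vanishing. Hence the trace
map~$\pi_*\omega_{\tX}[n] \to \omega_X^\bullet$ is an isomorphism over this
locus. Then so is its Grothendieck dual~$\cO_X \to \pi_*\cO_{\tX}$.
\end{proof}

\begin{remark}
If~$\dim(Y) = \dim(X) + e$ with~$e > 0$, the proof of
Proposition~\ref{prop:omega} identifies sections of~$\omega_X$ with
morphisms~$P \to P \otimes q^*\omega_Y[e]$. Such a morphism need not induce a
morphism~$Q \to Q \otimes q^*\omega_Y[e]$, because truncation does not commute
with shifts. This is where the argument needs the dimensions to be equal.
\end{remark}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:cm}}]
If~$X$ has rational singularities, then it is Cohen--Macaulay
by~\cite[Theorem~5.10]{KM}, and~$\pi^*$ is fully faithful by the projection
formula. The converse is contained in Theorem~\ref{thm:main}.
\end{proof}

\subsection{Derived invariance}

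The next lemma is essentially contained in~\cite{HLS}. We include a short proof.

\begin{lemma}
\label{lem:cm}
Let~$X$ and~$X'$ be projective varieties with~$\dim(X) > 0$
and~$\Dp(X) \simeq \Dp(X')$. If\,~$X'$ is Cohen--Macaulay of dimension~$n$, then
so is~$X$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:lo} the equivalence is induced by a fully faithful
functor~$\Phi = \Phi_P \colon \Dqc(X) \to \Dqc(X')$
with~$P \in \Db(X \times X')$. Let~$L$ and~$L'$ be line bundles on~$X$ and~$X'$,
and let~$G = \Phi^{-1}(L'^\vee) \in \Dp(X)$. Duality on~$X$ and~$X'$ gives
functorial isomorphisms
\begin{align*}
\rH^i(P \otimes p^*\omega_X^\bullet \otimes (L \boxtimes L'))
&\cong \Ext^i(\Phi(G), \Phi(L \otimes \omega_X^\bullet))\\
&\cong \Ext^i(G, L \otimes \omega_X^\bullet)
\cong \Ext^{-i}(L,G)^\vee\\
&\cong \Ext^{-i}(\Phi(L), L'^\vee)^\vee\\
&\cong \rH^i(P \otimes q^*\omega_{X'}^\bullet \otimes (L \boxtimes L')).
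\end{align*}
By Lemma~\ref{lem:cohomology} the complexes~$P \otimes p^*\omega_X^\bullet$
and~$P \otimes q^*\omega_{X'}^\bullet$ have isomorphic cohomology sheaves.

Let~$x \in X$ be a closed point. As~$\Phi(\cO_x) \ne 0$, there is a closed
point~$x' \in X'$ such that the stalk of~$P$ at~$(x,x')$ is nonzero. Let~$s$ be
the top degree in which this stalk has cohomology. By local duality the top
degree of~$\omega_X^\bullet$ at~$x$ is~$-\depth(\cO_{X,x})$, and the top degree
of~$\omega_{X'}^\bullet$ at~$x'$ is~$-n$. By the Nakayama lemma top degrees add
under tensor product, so
\begin{equation*}
s - \depth(\cO_{X,x}) = s - n.
\end{equation*}
Thus, $X$ has depth~$n$ at every closed point. Considering a smooth point, we
obtain~$\dim(X) = n$, and therefore~$X$ is Cohen--Macaulay.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:invariance}}]
By~\cite[Proposition~1.11]{Or06} an object~$G \in \Db(X)$ is perfect if and only
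if~$\Ext^\bullet(G,F)$ is finite-dimensional for all~$F \in \Db(X)$. So in both
cases we have an equivalence~$\Dp(X) \simeq \Dp(X')$. Assume that~$X'$ has
rational singularities and~$\dim(X) > 0$. By Lemma~\ref{lem:cm} the variety~$X$
is Cohen--Macaulay and~$\dim(X) = \dim(X')$. The composition of the equivalence
with the pullback to a resolution of~$X'$ is an equidimensional geometric
categorical resolution of~$X$. Hence~$X$ has rational singularities by
Corollary~\ref{cor:cm}. The other implication follows by symmetry.
\end{proof}

\section{Resolutions of irrational singularities}
\label{sec:examples}

In this section we construct geometric categorical resolutions of some
irrational singularities and prove Theorem~\ref{thm:counterexample}.

\subsection{Correcting the pullback functor}

The next proposition is a version of the gluing construction
of~\cite{BD,Lu12,KL}, carried out inside the derived category of a smooth
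variety.

\begin{proposition}
\label{prop:gluing}
Let~$\pi \colon V \to X$ be a resolution of a projective variety, let~$x \in X$
be a closed point with ideal sheaf\,~$\fm_x$, and let~$C$ be a closed subscheme
of the fiber~$\pi^{-1}(x)$ such that
\begin{equation}
\label{eq:acyclic}
\pi_*\cI_C \cong \fm_x.
\end{equation}
Let~$\rho \colon Y \to V$ be a morphism from a smooth projective variety
with~$\rho_*\cO_Y \cong \cO_V$, and let~$\cE \in \Db(Y)$ be an exceptional
object such that
\begin{equation}
\label{eq:conditions}
\rho_*\cE \cong \cO_C,
\qquad
\Ext^\bullet(\cE, \rho^*\Db(V)) = 0,
\qquad
\Supp(\cE) \ne Y.
\end{equation}
Set~$g = \pi \circ \rho$. Then there is a fully faithful Fourier--Mukai
functor~$\Phi \colon \Dp(X) \to \Db(Y)$ that agrees with~$g^*$ on the complement
of\,~$\Supp(\cE)$.
\end{proposition}

\begin{proof}
The natural morphism~$\pi^*\cO_x \to \cO_C \cong \rho_*\cE$ corresponds by
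adjunction to a morphism~$g^*\cO_x \to \cE$. Let~$\Gamma \subset X \times Y$ be
the graph of~$g$. The derived restriction of~$\cO_\Gamma$ to~$\{x\} \times Y$
is~$g^*\cO_x$, so we have morphisms
\begin{equation*}
\cO_\Gamma \longrightarrow \cO_x \boxtimes g^*\cO_x
\longrightarrow \cO_x \boxtimes \cE.
\end{equation*}
Let~$P \in \Db(X \times Y)$ be the cone of their composition, shifted by~$[-1]$,
and let~$\Phi = \Phi_P$. For~$G \in \Dp(X)$ we obtain a functorial distinguished
triangle
\begin{equation}
\label{eq:triangle}
\Phi(G) \longrightarrow g^*G \longrightarrow G\vert_x \otimes \cE.
\end{equation}
In particular, $\Phi$ agrees with~$g^*$ away from~$\Supp(\cE)$.

Let~$L$ be a line bundle on~$X$. The functor~$\rho_*$ takes the second arrow
of~\eqref{eq:triangle} for~$G = L$ to the restriction
map~$\pi^*L \to \pi^*L\vert_C$. Hence~$\rho_*\Phi(L) \cong \pi^*L \otimes \cI_C$.
Using~\eqref{eq:acyclic}, \eqref{eq:conditions}, and the exceptionality
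of~$\cE$, we obtain
\begin{equation}
\label{eq:two-computations}
g_*\Phi(L) \cong L \otimes \fm_x
\qquad\text{and}\qquad
\Ext^\bullet(\cE,\Phi(L)) \cong \CC[-1].
\end{equation}

Let~$\cO(1)$ be very ample on~$X$, and choose~$k_0$ such that~$\fm_x(k)$ has no
higher cohomology for~$k \ge k_0$. We apply~$\Ext^\bullet(-,\Phi(L))$ to the
triangle~\eqref{eq:triangle} for~$G = L(-k)$. By~\eqref{eq:two-computations}
this gives a distinguished triangle
\begin{equation*}
\CC[-1] \longrightarrow \rH^\bullet(X,\fm_x(k)) \longrightarrow
\Ext^\bullet(\Phi(L(-k)),\Phi(L)).
\end{equation*}
For~$k \ge k_0$ the last term is therefore concentrated in degree zero and has
dimension
\begin{equation*}
h^0(X,\fm_x(k)) + 1 = h^0(X,\cO(k)).
\end{equation*}
The same holds for~$\Ext^\bullet(L(-k),L)$. The map
\begin{equation*}
\Hom(L(-k),L) \longrightarrow \Hom(\Phi(L(-k)),\Phi(L))
\end{equation*}
is injective because~$g$ is dominant and~$\Phi$ agrees with~$g^*$ on a dense
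open subset. Hence it is bijective.

The line bundles~$L(-k)$ with~$k \ge k_0$ generate~$\Dp(X)$ as a thick
subcategory; see~\cite[Theorem~4]{Or09}. So~$\Phi$ induces an isomorphism
on~$\Ext^\bullet(G,L)$ for each perfect complex~$G$ and each line bundle~$L$.
Since line bundles thickly generate~$\Dp(X)$, the functor~$\Phi$ is fully
faithful.
\end{proof}

\subsection{The exceptional object}

The use of blowups to realize glued categories geometrically is due to
Orlov~\cite{Or16}. In the next lemma we do this without increasing the
dimension. The sheaf~$\cO_C$ itself need not be exceptional, but we can write
it, up to a shift, as the pushforward of an exceptional line bundle on an
auxiliary variety.

\begin{lemma}
\label{lem:blowups}
Let~$C \subsetneq W \subset V$, where~$V$ and~$W$ are smooth projective
varieties and~$C$ is a smooth closed subscheme, possibly disconnected. Assume
that
\begin{equation*}
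\rH^\bullet(W,\cO_W) = \CC
\qquad\text{and}\qquad
\cN_{W/V} \cong L^{\oplus r}
\end{equation*}
for a line bundle~$L$ on~$W$ and some~$r \ge 3$. Then there are a
composition~$\rho \colon Y \to V$ of three blowups with smooth centers and an
exceptional object~$\cE \in \Db(Y)$ satisfying~\eqref{eq:conditions}.
\end{lemma}

\begin{proof}
The exceptional divisor of~$V_1 = \Bl_W(V)$ is~$W \times \PP^{r-1}$. Choosing a
point~$0$ on a line in~$\PP^{r-1}$, we obtain closed embeddings
\begin{equation*}
C \times \{0\} \subset W \times \PP^1 \subset V_1.
\end{equation*}
Let~$V_2 = \Bl_{C \times \{0\}}(V_1)$, and let
\begin{equation*}
Z \cong \Bl_{C \times \{0\}}(W \times \PP^1) \subset V_2
\end{equation*}
be the strict transform of~$W \times \PP^1$. It is smooth of
codimension~$r - 1 \ge 2$, and~$\rH^\bullet(Z,\cO_Z) = \CC$. Let~$D \subset Z$
be the exceptional divisor, and consider the exceptional line bundle
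\begin{equation*}
F = \cO_Z(-D) \otimes \cO_{\PP^1}(-1).
\end{equation*}
Its pushforward to~$W \times \PP^1$ is the kernel of the
surjection~$\cO_W \boxtimes \cO_{\PP^1}(-1) \to \cO_{C \times \{0\}}$.
As~$\cO_{\PP^1}(-1)$ is acyclic, the pushforward of~$F$ to~$W$ is~$\cO_C[-1]$.

Let~$\sigma \colon Y = \Bl_Z(V_2) \to V_2$ be the third blowup,
let~$i \colon E \to Y$ be the embedding of its exceptional divisor, and
let~$f \colon E \to Z$ be the projection. We set
\begin{equation*}
\cE = i_*f^*F[1].
\end{equation*}
The functor~$i_*f^*$ is fully faithful by the blowup formula~\cite{Or92},
so~$\cE$ is exceptional. It is supported on~$E$, and
since~$f_*\cO_E \cong \cO_Z$, we have~$\rho_*\cE \cong \cO_C$. Finally,
for~$G \in \Db(V_2)$ we have
\begin{equation*}
\Ext^\bullet(i_*f^*F, \sigma^*G) \cong
\Ext^\bullet\bigl(f^*F,\, f^*(G\vert_Z) \otimes \cO_E(E)[-1]\bigr) = 0,
\end{equation*}
because~$\cO_E(E)$ restricts to~$\cO(-1)$ on the fibers~$\PP^{r-2}$ of~$f$.
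\end{proof}

\subsection{Examples}

We begin with two nonnormal examples.

\begin{example}
\label{ex:pinched}
Let~$X$ be the projective variety obtained from~$V = \PP^n$, $n \ge 4$, by
identifying two points, and let~$C \subset V$ be this pair of points.
Then~\eqref{eq:acyclic} holds by the definition of~$\cO_X$. The line~$W$
through~$C$ has normal bundle~$\cO(1)^{\oplus(n-1)}$. By Lemma~\ref{lem:blowups}
and Proposition~\ref{prop:gluing} the category~$\Dp(X)$ embeds into the derived
category of a resolution of~$X$.
\end{example}

\begin{example}
\label{ex:cubic}
Let~$X$ be a nodal plane cubic, let~$\PP^1 \to X$ be its normalization, and
let~$C \subset \PP^1$ be the preimage of the node. We apply
Lemma~\ref{lem:blowups} to the chain
\begin{equation*}
C \times \{0\} \subset \PP^1 \times \{0\} \subset \PP^1 \times \PP^3
\end{equation*}
and then Proposition~\ref{prop:gluing} to the
composition~$Y \to \PP^1 \times \PP^3 \to \PP^1$. This gives a geometric
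categorical resolution of~$X$ of dimension~$4$. Thus, the assumption on the
dimension in Corollary~\ref{cor:cm} cannot be omitted.
\end{example}

To obtain a normal variety we take for~$C$ a contractible elliptic curve on a
rational surface.

\begin{proof}[Proof of Theorem~\textup{\ref{thm:counterexample}}]
Let~$W$ be the blowup of~$\PP^2$ at the twelve points in which a smooth cubic
meets a quartic transversely. Let~$h$ be the class of a line,
let~$e_1,\dots,e_{12}$ be the exceptional curves, and let~$C \subset W$ be the
strict transform of the cubic. Then~$C$ is an elliptic curve with~$C^2 = -3$.
The ideal of the twelve points is generated by the cubic and the quartic, so
the class
\begin{equation*}
M = 4h - \sum e_i = C + h
\end{equation*}
is globally generated. We have~$M \cdot C = 0$. Any other irreducible curve has
nonnegative intersection with both~$C$ and~$h$. If its intersection with~$h$ is
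zero, it is one of the~$e_i$ and meets~$C$. So~$C$ is the only irreducible curve
of $M$-degree zero.

Let~$A$ be a very ample line bundle on~$W$, let~$r = n - 2 \ge 3$, and
let~$V \to W$ be the projective bundle of rank one quotients
of~$\cO_W \oplus A^{\oplus r}$. We identify~$W$ with the section given by the
quotient~$\cO_W$, so that
\begin{equation*}
\cN_{W/V} \cong (A^{-1})^{\oplus r}.
\end{equation*}
The tautological class~$\xi$ is globally generated and maps~$V$ onto the cone
over the Segre embedding of~$W \times \PP^{r-1}$. This map contracts~$W$ and is
injective on its complement. Hence the sum of~$\xi$ and the pullback of~$M$ is
globally generated, and~$C$ is the only irreducible curve on which it has degree
zero. Stein factorization gives a birational morphism
\begin{equation*}
\pi \colon V \longrightarrow X
\end{equation*}
onto a normal projective variety of dimension~$n$. It contracts~$C$ to a
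point~$x$ and is an isomorphism on~$V \setminus C$.

Let us check~\eqref{eq:acyclic}. Since~$X$ is normal and~$C$ is reduced, we
have~$\rR^0\pi_*\cI_C = \fm_x$. The conormal bundle of~$C$ in~$V$ is an
extension of~$\cO_C(-C)$ by~$A\vert_C^{\oplus r}$. So for each~$k \ge 1$ the
bundle
\begin{equation*}
\cI_C^k/\cI_C^{k+1} \cong \Sym^k\cN_{C/V}^\vee
\end{equation*}
is filtered by line bundles of positive degree on the elliptic curve~$C$, and
hence has no higher cohomology. The theorem on formal functions then
gives~$\rR^i\pi_*\cI_C = 0$ for~$i > 0$, and~\eqref{eq:acyclic} follows.
Moreover,
\begin{equation*}
\rR^1\pi_*\cO_V \cong \rH^1(C,\cO_C) \otimes \cO_x \ne 0,
\end{equation*}
so~$x$ is an irrational singular point of~$X$. This proves~(i).

Finally, the chain~$C \subset W \subset V$ satisfies the assumptions of
Lemma~\ref{lem:blowups}. If~$\rho \colon Y \to V$ is the morphism constructed
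there, then~$g = \pi \circ \rho$ is a resolution of~$X$, and
Proposition~\ref{prop:gluing} proves~(ii).
\end{proof}

\end{document}
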